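\documentclass{amsart}
\usepackage{amsmath,amssymb,hyperref}
\numberwithin{equation}{section}

\newtheorem{theorem}[subsection]{Theorem}
\newtheorem{proposition}[subsection]{Proposition}
\newtheorem{lemma}[subsection]{Lemma}
\newtheorem{corollary}[subsection]{Corollary}
\newtheorem{conjecture}[subsection]{Conjecture}
\newtheorem{definition}[subsection]{Definition}

\def\BK{\mathbb{K}}
\def\BN{\mathbb{N}}
\def\BZ{\mathbb{Z}}
\def\CM{\mathcal{M}}
\def\CV{\mathcal{V}}
\def\fg{\mathfrak{g}}
\def\fgl{\mathfrak{gl}}
\def\fm{\mathfrak{m}}
\def\bv{\boldsymbol{v}}
\def\bw{\boldsymbol{w}}
\def\bd{\boldsymbol{d}}
\def\br{\mathbf{r}}
\def\sx{\mathsf{x}}
\def\sy{\mathsf{y}}
\def\sn{\mathsf{n}}
\def\sm{\mathsf{m}}
\def\vac{\varnothing}
\def\cR{\check{R}}
\DeclareMathOperator{\Stab}{Stab}
\DeclareMathOperator{\Attr}{Attr}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
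\DeclareMathOperator{\Ker}{Ker}
\DeclareMathOperator{\gr}{gr}

\begin{document}

\title{Yangians of quivers and slice intertwiners}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the conjecture of Maulik and Okounkov that all relations in the Yangian of a quiver come from slices of Nakajima quiver varieties, and show that the slices attached to vertices and arrows suffice. We also prove that the Yangian of an arbitrary quiver is presented by the RTT relations.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{}
Fix a finite quiver $Q$, possibly with loops and multiple edges, and write $I$ for its set of vertices. Maulik and Okounkov \cite{MO} attached to $Q$ a Hopf algebra $Y$, called its Yangian. It is built from the equivariant cohomology groups
$$
F_i = \bigoplus_{\bv \in \BN^I} F_{i,\bv}, \qquad F_{i,\bv} = H^*_T(\CM_{\bv,\delta_i}) \otimes_{H_T^*(\mathrm{pt})} \BK
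$$
of Nakajima quiver varieties with one-dimensional framing, where $\BK$ is the fraction field of $H^*_T(\mathrm{pt})$. Stable envelopes produce solutions
\begin{equation}
\label{eqn:r}
R_{ij}(u) = 1 + \frac{\hbar\, \br}{u} + O(u^{-2}) \ \in\ \End(F_i \otimes F_j)[[u^{-1}]]
\end{equation}
of the Yang--Baxter equation, and $Y$ is the algebra of operators generated by their matrix coefficients. This definition provides generators but no relations. Our goal is to determine the relations.

Let $\fgl$ be the $\BZ^I$-graded Lie algebra whose elements of degree $\beta$ are collections of linear maps $F_{i,\bv} \to F_{i,\bv+\beta}$, one for each $i$ and $\bv$. The trace identifies $\fgl$ with the graded dual of the space of matrix coefficients
$$
\fm = \bigoplus_{i,\bv,\bv'} \Hom(F_{i,\bv}, F_{i,\bv'}).
$$
For $m \in \fm$, put $\br(m) = \Tr_1((m \otimes 1)\br) \in \fgl$. These operators form the \textbf{Maulik--Okounkov Lie algebra}
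\begin{equation}
\label{eqn:g}
\fg = \br(\fm) = \mathrm{span}(v_i,w_i)_{i \in I} \oplus \bigoplus_{\beta \neq 0} \fg_\beta,
\end{equation}
where $v_i$ and $w_i$ act by the entries of the dimension and framing vectors. The Yangian is a filtered deformation of $U(\fg[u])$. The core Yangian of \cite[Section 6.1]{MO}, in which the central elements coming from the framing are removed, corresponds to the subalgebra
$$
\fg' = \mathrm{span}(\kappa_i)_{i \in I} \oplus \bigoplus_{\beta \neq 0} \fg_\beta, \qquad \kappa_i = w_i - 2v_i + \sum_{h : i \to j} v_j .
$$
The last sum runs over the arrows of the doubled quiver.

\subsection{}
We let $\xi \in \fgl$ act on tensor products of the $F_i$ by the Leibniz rule. For a linear map $C$ between two such tensor products we write $[\xi,C] = \xi C - C\xi$.

Certain paths $p$ in the doubled quiver determine torus-fixed points of affine quiver varieties. The transversal slice at such a point gives a \textbf{slice intertwiner}
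$$
C_p : F_j \otimes F_i \longrightarrow F_{k_1} \otimes \dots \otimes F_{k_\ell},
$$
which commutes with $R$-matrices up to a scalar \cite[Section 6.2]{MO}. There is one such map for each ordering of the factors of the target.

An intertwiner $C$ yields relations in the Yangian, such as \eqref{eqn:slice relation} below. Their leading terms are the elements $\rho(C,m) \in \fm$ defined by
$$
\Tr\big(\rho(C,m)\, \xi\big) = \Tr\big(m\, [\xi,C]\big) \qquad \text{for all } \xi \in \fgl .
$$
Here $m$ is a linear map from a graded piece of the target of $C$ to a graded piece of its source. The elements $\rho(C,m)$ belong to the annihilator $(\fg')^\perp \subset \fm$, which is the space of all linear relations among the matrix coefficients of $\fg'$. Maulik and Okounkov conjectured that all relations come from slices. In our notation this reads as follows.

\begin{conjecture}[{\cite[Section 6.4]{MO}}]
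\label{conj}
The elements $\rho(C,m)$, as $C$ runs over the slice intertwiners, span $(\fg')^\perp$.
\end{conjecture}

Our main result needs only the paths of length $0$ and $1$, that is, the vertices $i$ and the arrows $h$ of the doubled quiver.

\begin{theorem}
\label{thm:slices}
For every quiver $Q$ we have
$$
\fg' = \big\{ \xi \in \fgl \ :\ [\xi,C_i] = [\xi,C_h] = 0 \text{ for all vertices } i \text{ and arrows } h \big\},
$$
where all orderings of the targets are allowed. In particular, Conjecture \ref{conj} holds, and finitely many slice intertwiners suffice.
\end{theorem}

\subsection{}
The same method gives a presentation of $Y$ itself. Let $X$ be the $\BK$-algebra generated by the entries of matrices $\tau_i^{(n)}$, for $i \in I$ and $n \geq 0$, whose rows and columns are indexed by a homogeneous basis of $F_i$. The defining relations are
\begin{equation}
\label{eqn:rtt}
R_{ij}(u-u')\, T_i(u)_1\, T_j(u')_2 = T_j(u')_2\, T_i(u)_1\, R_{ij}(u-u'),
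\end{equation}
where
$$
T_i(u) = 1 + \hbar \sum_{n \geq 0} \tau_i^{(n)} u^{-n-1}.
$$
Each entry of \eqref{eqn:rtt} is a finite sum with coefficients rational in $u-u'$, and we read it with denominators cleared. The Yang--Baxter equation gives a surjection $X \to Y$.

\begin{theorem}
\label{thm:rtt}
For every quiver $Q$, the elements of $\fgl$ which commute with all $R_{ij}(u)$ are exactly those of $\fg$, and the map $X \to Y$ is an isomorphism.
\end{theorem}

\subsection{}
Our starting point is an idea of Negu\c{t} \cite{Ne}. To compare a $K$-theoretic quantum group with a Hall algebra, he uses the intertwining property and induction on the dimension vector to reduce every matrix coefficient of the $R$-matrix to the coefficient between two vacuum vectors. That coefficient is a tautological class. We apply this reduction to an unknown symmetry $\xi \in \fgl$ of the intertwiners. The results of \cite{Ne} are not used, so nothing below depends on the conjecture made there. The argument has four steps.

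\medskip
\noindent\textbf{Step 1:} For an arrow $h : i \to j$ of weight $t_h$, an identity between $C_i$, $C_j$ and $C_h$ determines $R_{ji}(t_h)$. So if $\xi$ commutes with the slices, it commutes with this one value of the $R$-matrix (Proposition \ref{prop:step 1}).

\medskip
\noindent\textbf{Step 2:} We take vacuum coefficients in the Yang--Baxter equation. Going along an arrow and back shows that a certain power series is periodic, hence constant. This yields an element of $\fg$ which agrees with $\xi$ on the vacuum (Proposition \ref{prop:step 2}).

\medskip
\noindent\textbf{Step 3:} Inserting the vacuum into the first argument of $C_i$ gives a map which lowers the dimension vector and is injective away from the vacuum. By induction, $\xi$ is determined by its vacuum coefficients (Proposition \ref{prop:step 3}).

\medskip
\noindent\textbf{Step 4:} Steps 2 and 3 also compute the centralizer of the $R$-matrices. This controls the leading terms of \eqref{eqn:rtt} and gives Theorem \ref{thm:rtt}.

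\subsection{}
For the Jordan quiver, slice intertwiners are Virasoro screening operators, and this case is treated in the second part of \cite{MO}. The RTT algebra of the Jordan quiver was compared with the affine Yangian of $\fgl_1$ by Litvinov and Vilkoviskiy \cite{LV}. Theorem \ref{thm:rtt} identifies that algebra with $Y$.

For a simple Lie algebra, the RTT presentation was stated by Drinfeld \cite{Dr} and proved by Wendlandt \cite{We}, using complete reducibility of finite-dimensional modules. The passage from leading terms to a presentation in Step 4 is the standard one, used in \cite{We}. The Yangians of ADE quivers were studied by McBreen \cite{Mc}.

For general $Q$, Botta--Davison \cite{BD} and Schiffmann--Vasserot \cite{SV} identified the positive half of $Y$ with a cohomological Hall algebra, and \cite{BD} identified $\fg$ with a generalized Kac--Moody algebra. Those results describe these algebras by other generators. To our knowledge, neither of our theorems was known for general quivers.

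We work over the field $\BK$ and with the positive stability condition throughout. We make no claim about integral forms.

\section{Quiver varieties and $R$-matrices}

\subsection{}
The doubled quiver has two opposite arrows $h,\bar h$ for each edge of $Q$. Let $T$ be the torus whose character lattice $\Lambda$ is generated by $\hbar$ and the $t_h$, subject to
$$
t_h + t_{\bar h} = \hbar .
$$
Define $\deg : \Lambda \to \BZ$ by $\deg t_h = 1$ and $\deg \hbar = 2$.

The \textbf{Nakajima quiver variety} $\CM_{\bv,\bw}$ parameterizes maps
$$
X_h : t_h \otimes V_i \to V_j \quad (h : i \to j), \qquad A_i : W_i \to V_i, \qquad B_i : \hbar \otimes V_i \to W_i
$$
up to $\prod_i GL(V_i)$, where $\dim V = \bv$ and $\dim W = \bw$. The maps must satisfy the moment map equation, and $V$ must be generated by the image of $A$. The twists by characters specify the action of $T$. We write $\CV_i$ for the tautological bundles, and we use two facts.

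\begin{itemize}
\item The variety $\CM_{\bv,\bw}$ is smooth and has a projective map $\pi$ to an affine variety. The coordinate ring of the latter is generated by traces of cycles in the $X_h$ and by the matrix entries of the products $BX_{h_n} \cdots X_{h_1}A$, which we call \textbf{path functions} \cite{Na}.

\item The ring $H^*(\CM_{\bv,\bw})$ is generated by the Chern classes of the $\CV_i$ (\textbf{Kirwan surjectivity} \cite{MN}). Hence torus-equivariant cohomology is free over the cohomology of a point, and is also generated by these classes.
\end{itemize}

The space $F_{i,0}$ is spanned by the \textbf{vacuum} $\vac$, and we write $\vac^*$ for the dual covector. We use the same symbols in tensor products. For $\bv \neq 0$, stability forces $F_{i,\bv} = 0$ unless the support of $\bv$ is connected and contains $i$.

\subsection{}
A \textbf{word} is a sequence $\sx = ((i_1,a_1),\dots,(i_\ell,a_\ell))$ with $i_s \in I$ and $a_s \in \Lambda$. Put $F_{\sx} = F_{i_1} \otimes \dots \otimes F_{i_\ell}$. The word determines a framing $W = L_1 \oplus \dots \oplus L_\ell$, where $L_s$ is a line at the vertex $i_s$ with $T$-weight $a_s$. Let
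$$
H_{\sx} = \bigoplus_{\bv} H^*_T(\CM_{\bv,\bw}) \otimes \BK
$$
for the resulting action of $T$. At a $T$-fixed point all traces of cycles vanish, and
\begin{equation}
\label{eqn:fixed}
\text{a path function from } L_r \text{ to } L_s \text{ is zero unless } a_s - a_r = \hbar + t_{h_1} + \dots + t_{h_n},
\end{equation}
where $h_1,\dots,h_n$ is the path. In particular, $\CM_{\bv,\delta_i}^T$ is projective.

The torus which rescales the lines $L_s$ has fixed locus $\bigsqcup \prod_s \CM_{\bv_s,\delta_{i_s}}$. We choose the chamber whose attracting locus $\Attr$ is the common zero set of the path functions from $L_r$ to $L_s$ with $r<s$. The \textbf{stable envelope} \cite[Chapter 3]{MO}, for the standard polarization, is defined when the $a_s$ are formal variables. It specializes to a map
$$
\Stab_{\sx} : F_{\sx} \to H_{\sx}.
$$
The locus $\Attr$ is a union of affine bundles $\Attr(Z)$ over the fixed components $Z$. If $\alpha$ is a class on $Z$, then $\Stab_{\sx}(\alpha)$ comes from a Borel--Moore class supported on $\Attr(Z)$ and on lower strata. The restriction of this class to $\Attr(Z)$ is the pull-back of $\pm\alpha$.

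For $\ell = 2$ and formal $a_1,a_2$, write $\Stab_+$ for this map and $\Stab_-$ for the map of the opposite chamber. One defines
$$
R_{i_1i_2}(a_1-a_2) = \Stab_-^{-1}\Stab_+, \qquad \cR_{ij}(u) = P\, R_{ij}(u),
$$
where $P$ is the flip. For $k \in I$ and a word $\sx$, define an operator on $F_k \otimes F_{\sx}$ and its vacuum coefficient by
$$
R_{k,\sx}(u) = R_{ki_\ell}(u-a_\ell) \cdots R_{ki_1}(u-a_1), \qquad \psi_k(u) = (\vac^* \otimes 1)\, R_{k,\sx}(u)\, (\vac \otimes 1).
$$
Taking the $a_s$ formal, the assignment $T_k(u) \mapsto R_{k,\sx}(u)$ defines an action of $X$ on $F_{\sx}[a_1,\dots,a_\ell]$. By definition, $Y$ is the image of $X$ in the product of these representations. For $m \in \fm$ we write $\tau^{(n)}(m) = \Tr(m\tau^{(n)})$.

\begin{theorem}[{\cite[Chapters 4 and 5]{MO}}]
\label{thm:mo}
The following hold.
\begin{enumerate}
\item[(a)] $R_{ij}(u)$ preserves the total dimension vector, is rational in $u$ on each graded piece, fixes $\vac \otimes \vac$, and has the form \eqref{eqn:r}. It satisfies $R_{12}(u)R_{21}(-u) = 1$ and
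$$
R_{12}(a)R_{13}(u+a)R_{23}(u) = R_{23}(u)R_{13}(u+a)R_{12}(a).
$$

\item[(b)] $\Stab_{\sx}$ intertwines $\psi_k(u)$ with cup product by $\prod_{x} \frac{u-x}{u-x-\hbar}$, where $x$ runs over the Chern roots of $\CV_k$.

\item[(c)] $\fg$ is a Lie algebra of the form \eqref{eqn:g}, and it commutes with all $R_{ij}(u)$.

\item[(d)] Filter $Y$ by giving $\tau^{(n)}(m)$ degree $n$. Then $\tau^{(n)}(m) \mapsto \br(m)u^n$ defines an isomorphism $\gr Y \cong U(\fg[u])$.
\end{enumerate}
\end{theorem}

\subsection{}
Call a word \textbf{ordered} if $\deg a_s - \deg a_r \leq 1$ for all $r<s$, and \textbf{narrow} if this inequality holds for all $r$ and $s$. The next two lemmas are versions of known facts about standard modules (compare \cite[Section 6.2]{MO} and \cite{VV}). The first is proved by the localization argument used in \cite{Ne}.

\begin{lemma}
\label{lem:ordered}
If $\sx$ is ordered, then $\Stab_{\sx}$ is an isomorphism. The operator $R_{ij}(u)$ is regular and invertible at every $a \in \Lambda$ with $|\deg a| \leq 1$, and $R_{ii}(0) = P$.
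\end{lemma}

\begin{proof}
By \eqref{eqn:fixed}, every $T$-fixed point lies in the closed subvariety $\Attr$. By the localization theorem, the Borel--Moore homology of $\Attr$ surjects onto $H_{\sx}$ after tensoring with $\BK$. By induction on the strata $\Attr(Z)$, this homology is spanned by the classes that define $\Stab_{\sx}$. So $\Stab_{\sx}$ is surjective. Its source and target have the same finite dimension for each $\bv$, by freeness and localization with respect to the framing torus. Hence it is bijective.

If $|\deg(a_1-a_2)| \leq 1$, this applies to both $\Stab_+$ and $\Stab_-$, which gives the second claim.

Finally, let $i_1 = i_2 = i$ and $a_1 = a_2$. The element of $GL(W_i)$ which exchanges $L_1$ and $L_2$ commutes with $T$, preserves the polarization and exchanges the chambers. It acts trivially on $H_{\sx}$, because $GL(W_i)$ is connected. Therefore $\Stab_+ = \Stab_- P$.
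\end{proof}

A \textbf{submodule} of $F_{\sx}$ is a subspace $Z$ such that $F_k \otimes Z$ is preserved by the coefficients of $R_{k,\sx}(u)$ for all $k$.

\begin{lemma}
\label{lem:narrow}
If $\sx$ is narrow, then the only submodules of $F_{\sx}$ are $0$ and $F_{\sx}$.
\end{lemma}

\begin{proof}
Let $Z$ be a submodule. The operator
$$
R_{\sx,\sx}(u) = R_{i_1,\sx}(u+a_1) \cdots R_{i_\ell,\sx}(u+a_\ell)
$$
on $F_{\sx} \otimes F_{\sx}$ preserves $F_{\sx} \otimes Z$. It is regular at $u=0$ by Lemma \ref{lem:ordered}.

By Theorem \ref{thm:mo}(a), the maps $\cR$ between the reorderings of the word $\sx\sx$ satisfy the relations of the symmetric group. The map $PR_{\sx,\sx}(0)$ is the one attached to the permutation that exchanges the two halves of $\sx\sx$. This permutation is a product of transpositions of equal letters. The map attached to each such transposition is conjugate to some $\cR_{ii}(0) = 1$. Hence $R_{\sx,\sx}(0) = P$, and so $Z \otimes F_{\sx} \subset F_{\sx} \otimes Z$. This forces $Z = 0$ or $Z = F_{\sx}$.
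\end{proof}

\section{Slice intertwiners}

\begin{definition}
Let $\gamma = (\gamma_k(u))_{k \in I}$ be rational functions with $\gamma_k(\infty) = 1$. A linear map $C : F_{\sx} \to F_{\sy}$ is an \textbf{intertwiner with factor} $\gamma$ if, for all $k \in I$,
\begin{equation}
\label{eqn:intertwiner}
(1 \otimes C)\, R_{k,\sx}(u) = \gamma_k(u)\, R_{k,\sy}(u)\, (1 \otimes C).
\end{equation}
\end{definition}

Kernels and images of intertwiners are submodules. Compositions and tensor products of intertwiners are intertwiners, and the factors multiply. If $a \in \Lambda$ is added to all weights in $\sx$ and $\sy$, then the same map $C$ is an intertwiner with factor $\gamma(u-a)$. By the Yang--Baxter equation, $\cR_{ij}(a_1-a_2)$ is an intertwiner with factor $1$ whenever it is defined.

\begin{lemma}
\label{lem:unique}
If $\sx$ is ordered and $\sy$ is narrow, then the intertwiners $F_{\sx} \to F_{\sy}$ with a given factor form a space of dimension at most $1$.
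\end{lemma}

\begin{proof}
Let $C$ be such an intertwiner and put $\lambda = \vac^* C$. The vacuum coefficient of \eqref{eqn:intertwiner} gives
$$
\lambda\, \psi_k(u) = \gamma_k(u)\, \lambda .
$$
Identify $F_{\sx}$ with $H_{\sx}$ by Lemma \ref{lem:ordered}. By Theorem \ref{thm:mo}(b), the coefficients of $\log \psi_k(u)$ span the same space as $v_k$ and the power sums in the Chern roots of $\CV_k$. So $\lambda$ is supported on a single $\CM_{\bv,\bw}$, with $\bv$ determined by $\gamma$. By Kirwan surjectivity, $\lambda$ is determined by its value on the unit class.

It remains to note that $\lambda$ determines $C$. Indeed, if $\lambda = 0$, then the image of $C$ is a proper submodule of $F_{\sy}$, so it is zero by Lemma \ref{lem:narrow}.
\end{proof}

\begin{lemma}
\label{lem:nondegenerate}
Let $C : F_{\sx} = F_j \otimes F_i \to F_{\sy}$ be a nonzero intertwiner. If $y \in F_j$ satisfies $C(y \otimes F_i) = 0$, then $y = 0$.
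\end{lemma}

\begin{proof}
Let $Z \subsetneq F_j$ be the space of all such $y$. By Lemma \ref{lem:narrow}, it suffices to show that $Z$ is a submodule. Write $R_{k,\sx}(u) = R_{02}R_{01}$ on $F_k \otimes F_j \otimes F_i$, and denote the coefficient of $u^{-n}$ by a superscript $(n)$. We show by induction on $n$ that $R_{01}^{(n)}$ preserves $U = F_k \otimes Z \otimes F_i$. We have
$$
R_{01}^{(n)} = R_{k,\sx}^{(n)} - \sum_{n'<n} R_{02}^{(n-n')} R_{01}^{(n')}.
$$
The sum preserves $U$ by the induction hypothesis. The first term maps $U$ into $F_k \otimes \Ker C$, because $\Ker C$ is a submodule. So $R_{01}^{(n)}(U) \subset F_k \otimes \Ker C$. Since $R_{01}^{(n)}$ does not act on the last factor, this means that it preserves $U$.
\end{proof}

\subsection{}
We now recall the slices that we need. For a vertex $i$, consider the words
$$
\sm_i = \big((i,\hbar),(i,0)\big), \qquad \sn_i = \big((k,t_g)\big)_{g : i \to k}.
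$$
For an arrow $h : i \to j$, consider
$$
\sm_h = \big((j,t_h+\hbar),(i,0)\big), \qquad
\sn_h = \big((k,t_h+t_g)\big)_{g : j \to k,\ g \neq \bar h}\ \big((k,t_g)\big)_{g : i \to k,\ g \neq h}.
$$
The letters of $\sn_i$ and $\sn_h$ may be taken in any order. The words $\sm_i,\sm_h$ are ordered, and the words $\sn_i,\sn_h$ are narrow.

For $p = i$ or $p = h$, let $x_p$ be the $T$-fixed representation with framing $\sm_p$ given by the following chain of isomorphisms, all other maps being zero:
$$
L_2 \xrightarrow{A} \mathbb{C}_{(i,0)} \xrightarrow{B} L_1, \qquad \text{respectively} \qquad
L_2 \xrightarrow{A} \mathbb{C}_{(i,0)} \xrightarrow{X_h} \mathbb{C}_{(j,t_h)} \xrightarrow{B} L_1 .
$$
The subscripts record the vertex and the weight. Let $V_p$ be the underlying $I$-graded $T$-module and $\bd_p$ its dimension vector. Adding a zero representation, we view $x_p$ as a point of the affine quiver variety for each $\bv \geq \bd_p$. Let $\bw$ and $\bw'$ be the framing vectors of $\sm_p$ and $\sn_p$.

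\begin{theorem}[{\cite[Section 3]{Na}, \cite[Sections 2.5 and 6.2]{MO}}]
\label{thm:slice}
The fiber $\pi^{-1}(x_p) \subset \CM_{\bv,\bw}$ is $T$-equivariantly identified with the central fiber of $\CM_{\bv-\bd_p,\bw'}$, which is a deformation retract of that variety. Restriction to this fiber defines a map
$$
\Sigma_p^* : H_{\sm_p} \to H_{\sn_p},
$$
which sends the characteristic classes of $\CV$ to those of $\CV \oplus V_p$. The composition
$$
C_p = \pm \Stab_{\sn_p}^{-1}\, \Sigma_p^*\, \Stab_{\sm_p} : F_{\sm_p} \longrightarrow F_{\sn_p}
$$
is an intertwiner. The sign depends only on $\bv$ and compares the polarizations.
\end{theorem}

The map $C_p$ lowers the dimension vector by $\bd_p$. It is surjective, by Kirwan surjectivity and Lemma \ref{lem:ordered}. By Theorem \ref{thm:mo}(b), its factor is
\begin{equation}
\label{eqn:factor}
\gamma_k(u) = \prod_{x \text{ a weight of } V_{p,k}} \frac{u-x}{u-x-\hbar}.
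\end{equation}

\begin{proposition}
\label{prop:injective}
Let $y \in F_{i,\bv}$ with $\bv \neq 0$. If $C_i(\vac \otimes y) = 0$, then $y = 0$.
\end{proposition}

\begin{proof}
Let $M = \CM_{\bv,2\delta_i}$ with framing $\sm_i$, and let $M' = \CM_{\bv,\delta_i}$ with framing $L_2$. Consider the closed subvariety
$$
Z = \{A|_{L_1} = 0\} \overset{\iota}{\hookrightarrow} M .
$$
On $Z$, the component of $B$ with values in $L_1$ is unconstrained. Thus $Z$ is a vector bundle $\mathrm{pr} : Z \to M'$ with fiber $\Hom(\hbar \otimes V_i, L_1)$. It is the attracting set of the fixed component $M'$. Since it is closed, we have
$$
\Stab_{\sm_i}(\vac \otimes y) = \pm\, \iota_* \mathrm{pr}^* y .
$$
Our hypothesis says that this class restricts to zero on $\pi^{-1}(x_i)$.

By \eqref{eqn:fixed}, the only path function that can be nonzero on $M^T$ is the entry $f$ of $BA$ from $L_2$ to $L_1$. Hence
$$
\Phi := \{f = 1\} \cap M^T = \pi^{-1}(x_i)^T
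$$
is projective. Rescaling $L_1$ preserves the smooth variety $M^T$ and rescales $f$, so $\Phi$ is a smooth divisor in $M^T$.

At a point of $M'^T$, the weight $0$ part of $V_i$ is the line $A(L_2)$. Indeed, $V \neq 0$ is generated by this line, and the maps $X_h$ raise the degree of the weight. Therefore $Z^T = M'^T \times \mathbb{A}^1$, and $f$ is the second projection. So $Z^T$ meets $\Phi$ transversally in $M^T$, along a copy $\nu : M'^T \hookrightarrow \Phi$ of $M'^T$.

Let $N$ be the part of the normal bundle of $Z$ on which $T$ acts with nonzero weights, restricted to this copy. Restricting $\iota_* \mathrm{pr}^* y$ first to $M^T$ and then to $\Phi$, the excess intersection formula gives
$$
\nu_*\big( y|_{M'^T} \cdot e(N) \big) = 0 .
$$
Multiply by an arbitrary polynomial $c$ in the Chern classes of the $\CV_k$, and integrate over $\Phi$. We obtain
$$
\int_{M'^T} y \cdot e(N) \cdot c = 0 .
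$$
By Kirwan surjectivity and localization, the classes $c$ span $H^*(M'^T) \otimes \BK$. The class $e(N)$ is invertible, and $M'^T$ is smooth and projective. Poincar\'e duality gives $y|_{M'^T} = 0$, and so $y = 0$.
\end{proof}

The following identity is a geometric form of the fusion procedure for $R$-matrices.

\begin{proposition}
\label{prop:fusion}
Let $h : i \to j$ be an arrow. For suitable orderings of $\sn_i$, $\sn_j$ and $\sn_h$, there is a constant $c \in \BK^\times$ such that
\begin{equation}
\label{eqn:fusion}
(C_j \otimes 1)(1 \otimes C_i) = c \cdot (1 \otimes C_h)\big(\cR_{ji}(t_h) \otimes 1\big)
\end{equation}
as maps out of $F_j \otimes F_i \otimes F_i$.
\end{proposition}

\begin{proof}
Order the targets so that $\sn_i = (j,t_h)\,\sn_i'$ and $\sn_j = (i,t_{\bar h})\,\sn_j'$. Let $\sn_j''$ be obtained from $\sn_j'$ by adding $t_h$ to all weights, and take $\sn_h = \sn_j''\sn_i'$. Since $t_h + t_{\bar h} = \hbar$, the left-hand side of \eqref{eqn:fusion} is a composition of intertwiners between the words
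$$
(j,t_h+\hbar)(i,\hbar)(i,0) \ \longrightarrow\ (j,t_h+\hbar)(j,t_h)\,\sn_i' \ \longrightarrow\ (i,\hbar)\,\sn_h .
$$
Here $C_j$ is used with its weights shifted by $t_h$. The right-hand side is a composition of intertwiners
$$
(j,t_h+\hbar)(i,\hbar)(i,0) \ \longrightarrow\ (i,\hbar)(j,t_h+\hbar)(i,0) \ \longrightarrow\ (i,\hbar)\,\sn_h ,
$$
in which the first arrow is defined and invertible by Lemma \ref{lem:ordered}.

Both compositions are surjective, hence nonzero. Both have the factor \eqref{eqn:factor} of $V_h = \mathbb{C}_{(i,0)} \oplus \mathbb{C}_{(j,t_h)}$. The weights of the source have degrees $3,2,0$, so it is ordered. Those of the target have degree $1$ or $2$, so it is narrow. Lemma \ref{lem:unique} completes the proof.
\end{proof}

\section{Reduction to the vacuum}

\subsection{}
The operation $C \mapsto [\xi,C]$ obeys the Leibniz rule for compositions and for tensor products, and it kills the flip $P$. We say that $\xi$ commutes with $C$ if $[\xi,C] = 0$. We now carry out Steps 1--3.

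\begin{proposition}
\label{prop:step 1}
If $\xi \in \fgl$ commutes with all $C_i$ and $C_h$, for all orderings of their targets, then it commutes with $R_{ji}(t_h)$ for every arrow $h : i \to j$.
\end{proposition}

\begin{proof}
Put $\Theta = [\xi,\cR_{ji}(t_h)]$. Applying $[\xi,\cdot\,]$ to \eqref{eqn:fusion} gives
$$
(1 \otimes C_h)(\Theta \otimes 1) = 0 .
$$
Take $z \in F_j \otimes F_i$ and write $\Theta z = \sum_s y_s \otimes y_s'$ with the $y_s \in F_i$ linearly independent. Then $C_h(y'_s \otimes F_i) = 0$ for all $s$. By Lemma \ref{lem:nondegenerate}, $y_s' = 0$ for all $s$. Hence $\Theta = 0$.
\end{proof}

\begin{proposition}
\label{prop:step 2}
Suppose that $\xi \in \fgl$ has degree $\beta \neq 0$ and commutes with $R_{ji}(t_h)$ for every arrow $h : i \to j$. Then there exists $\zeta \in \fg_\beta$ such that
$$
(\xi - \zeta)\,\vac = 0 \qquad \text{and} \qquad \vac^*(\xi-\zeta) = 0 \qquad \text{in every } F_i .
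$$
\end{proposition}

\begin{proof}
If neither $\beta$ nor $-\beta$ lies in $\BN^I$, take $\zeta = 0$.

Suppose that $\beta \in \BN^I$. The condition on $\vac^*$ then holds for degree reasons. Put $y_i = \xi\vac \in F_{i,\beta}$, and let $S$ be the support of $\beta$. We may assume that $S$ is connected, since otherwise all $y_i$ vanish. We have $F_{i,\beta} = 0$ for $i \notin S$, so only the vertices of $S$ need to be considered. Fix $i_0 \in S$ and set
$$
\zeta = -\frac{1}{\beta_{i_0}}\, \br(y_{i_0} \otimes \vac^*) \ \in\ \fg_\beta .
$$
We must prove that $y_i = \zeta\vac$ in $F_i$ for every $i \in S$.

First suppose that $S = \{i\}$ and that there is no loop at $i$. Then $F_{i,\beta} = 0$ unless $\beta = \delta_i$. In total degree $\delta_i$, the operator $R_{ii}(u)$ is the $R$-matrix $(u-\hbar P)/(u-\hbar)$ of $T^*\mathbb{P}^1$. So $\br = 1-P$ in this degree, and $\zeta \vac = y_i$.

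In all other cases, every vertex of $S$ lies on an arrow with both ends in $S$. Fix $l \in S$. For $i \in S$, define
$$
b_i(u) = (\vac^* \otimes 1)\, R_{il}(u)\, (y_i \otimes \vac) \ \in\ u^{-1}F_{l,\beta}[[u^{-1}]].
$$
By Theorem \ref{thm:mo}(b), the operators $\psi_i(u)$ on $F_{l,\beta}$ commute with each other, and
$$
1-\psi_i(u) = -\hbar\beta_i u^{-1} + O(u^{-2}).
$$
Since $\beta_i \neq 0$, we may define
$$
g_i(u) = (1-\psi_i(u))^{-1}\, b_i(u) \ \in\ F_{l,\beta}[[u^{-1}]].
$$
Its constant term for $i = i_0$ is $g_{i_0}(\infty) = \zeta\vac$.

Let $h : i \to j$ be an arrow with both ends in $S$, and put $t = t_h$. The operator $R_{ji}(t)$ fixes $\vac \otimes \vac$ and commutes with $\xi$. Hence it fixes
$$
z = \xi(\vac \otimes \vac) = y_j \otimes \vac + \vac \otimes y_i .
$$
It also fixes $\vac^* \otimes \vac^*$. Apply the equation
$$
R_{12}(t)R_{13}(u+t)R_{23}(u) = R_{23}(u)R_{13}(u+t)R_{12}(t)
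$$
to $z \otimes \vac \in F_j \otimes F_i \otimes F_l$, and pair the first two factors with $\vac^* \otimes \vac^*$. The operator $R_{12}(t)$ drops out on both sides, and we get
$$
b_j(u+t) + \psi_j(u+t)\, b_i(u) = \psi_i(u)\, b_j(u+t) + b_i(u).
$$
Equivalently,
\begin{equation}
\label{eqn:shift}
g_j(u+t_h) = g_i(u).
\end{equation}
Combining \eqref{eqn:shift} for $h$ and for $\bar h$, we find
$$
g_i(u+\hbar) = g_j(u+t_h) = g_i(u).
$$
In characteristic $0$, a periodic power series in $u^{-1}$ is constant. Since $S$ is connected, \eqref{eqn:shift} shows that all the $g_i$ equal the same constant $\zeta\vac$. That is,
$$
b_i(u) = (1-\psi_i(u))\, \zeta\vac \qquad \text{in } F_{l,\beta}, \text{ for all } i,l \in S.
$$
This is an identity of rational functions. Take $l = i$ and $u = 0$. Since $R_{ii}(0) = P$, we have $b_i(0) = y_i$, and $\psi_i(0)$ vanishes on $F_{i,\beta}$. Thus $y_i = \zeta\vac$, as required.

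Finally, suppose that $-\beta \in \BN^I$. Put $\eta_i = \vac^*\xi$ and use the covectors
$$
b_i(u) = (\eta_i \otimes \vac^*)\,R_{il}(u)\,(\vac \otimes 1)
$$
on $F_{l,-\beta}$. The operator $R_{ji}(t)$ fixes $\eta_j \otimes \vac^* + \vac^* \otimes \eta_i$, and the Yang--Baxter equation now gives
$$
b_j(u+t)\,(1-\psi_i(u)) = b_i(u)\,(1-\psi_j(u+t)).
$$
The rest of the argument is the same, with $g_i = b_i(1-\psi_i)^{-1}$.
\end{proof}

\begin{proposition}
\label{prop:step 3}
Suppose that a homogeneous $\xi \in \fgl$ commutes with $C_i$ for all $i \in I$, for one ordering of each target. If $\xi\vac = 0$ and $\vac^*\xi = 0$ in every $F_i$, then $\xi = 0$.
\end{proposition}

\begin{proof}
We prove that $\xi$ kills $F_{i,\bv}$ for all $i$, by induction on $|\bv| = \sum_k v_k$. The case $\bv = 0$ is part of the hypothesis. Let $y \in F_{i,\bv}$ with $\bv \neq 0$. Then
$$
C_i(\vac \otimes \xi y) = C_i\, \xi\, (\vac \otimes y) = \xi\, C_i(\vac \otimes y).
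$$
The vector $C_i(\vac \otimes y)$ has total dimension vector $\bv - \delta_i$. It is therefore a sum of pure tensors whose factors are all killed by $\xi$, by the induction hypothesis. Hence $C_i(\vac \otimes \xi y) = 0$. If $\xi y$ has nonzero dimension vector, then it vanishes by Proposition \ref{prop:injective}. Otherwise it vanishes because $\vac^*\xi = 0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:slices}]
We first check that $\fg'$ commutes with every slice intertwiner $C_p$. The coefficient of $u^{-1}$ in \eqref{eqn:intertwiner} shows that $[\br(m),C_p] = 0$ whenever $m$ has nonzero degree, since such an $m$ is traceless. So the spaces $\fg_\beta$ with $\beta \neq 0$ commute with $C_p$. So do the $\kappa_i$: a slice lowers $\bv$ by $\bd_p$, and lowers $\bw$ by the Cartan matrix applied to $\bd_p$.

Conversely, suppose that $\xi$ commutes with all $C_i$ and $C_h$. These maps are homogeneous, so we may assume that $\xi$ has some degree $\beta$.

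If $\beta \neq 0$, let $\zeta \in \fg_\beta$ be given by Propositions \ref{prop:step 1} and \ref{prop:step 2}. If $\beta = 0$, then $\xi$ acts on $\vac \in F_i$ by a scalar $c_i$, and we let $\zeta = \sum_i c_i\kappa_i$. In both cases $\xi - \zeta$ satisfies the hypotheses of Proposition \ref{prop:step 3}. Hence $\xi = \zeta \in \fg'$.

The elements $\rho(C_i,m)$ and $\rho(C_h,m)$ span a graded subspace of $\fm$, and we have just shown that its annihilator in $\fgl$ is $\fg'$. Each graded piece of $\fgl$ is the full dual of a graded piece of $\fm$, so this subspace equals $(\fg')^\perp$.
\end{proof}

\section{The RTT presentation}

\begin{proposition}
\label{prop:centralizer}
If $\xi \in \fgl$ commutes with all $R_{ij}(u)$, then $\xi \in \fg$.
\end{proposition}

\begin{proof}
We may assume that $\xi$ has some degree $\beta$. Fix an ordering of each $\sn_i$. Applying $[\xi,\cdot\,]$ to \eqref{eqn:intertwiner} shows that $[\xi,C_i]$ is an intertwiner with the same factor as $C_i$. By Lemma \ref{lem:unique},
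$$
[\xi,C_i] = c_iC_i \qquad \text{for some } c_i \in \BK,
$$
and $c_i = 0$ if $\beta \neq 0$. Since $[v_k,C_i] = -\delta_{ik}C_i$, we may replace $\xi$ by $\xi + \sum_i c_iv_i$ and assume that $\xi$ commutes with all $C_i$.

Now choose $\zeta \in \fg'$ as in the proof of Theorem \ref{thm:slices}. This is possible because the hypothesis of Proposition \ref{prop:step 2} holds by assumption. Proposition \ref{prop:step 3} gives $\xi = \zeta$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:rtt}]
The first claim follows from Proposition \ref{prop:centralizer} and Theorem \ref{thm:mo}(c). For the second, filter $X$ by giving $\tau^{(n)}(m)$ degree $n$, with $X_{\leq -1} = 0$. We derive two consequences of \eqref{eqn:rtt}.

First, rewrite \eqref{eqn:rtt} as
$$
[T_1,T_2] = T_2T_1(R-1) - (R-1)T_1T_2 .
$$
Expand $R-1$ in negative powers of $u-u'$, in the region $|u| \gg |u'|$, and take the coefficient of $u^{-n-1}u'^{\,-n'-1}$. On the right-hand side, the terms without generators cancel. The terms linear in the generators have degree at most $n+n'$, and the quadratic terms have degree at most $n+n'-1$. Therefore
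\begin{equation}
\label{eqn:commutator}
[\tau^{(n)}(m),\tau^{(n')}(m')] \in \tau^{(n+n')}(\fm) + X_{\leq n+n'-1}.
\end{equation}

Second, fix an entry of \eqref{eqn:rtt} and substitute $u' = u-a$, where $a \in \BK$ avoids the finitely many poles of $R$ involved in that entry. The coefficient of $u^{-n-1}$ shows that the corresponding entry of
$$
\big[R_{ij}(a),\ \tau_i^{(n)} \otimes 1 + 1 \otimes \tau_j^{(n)}\big]
$$
lies in $X_{\leq n-1}$. These entries have the form $\tau^{(n)}(m)$, and the elements $m$ which occur span a graded subspace of $\fm$ that does not depend on $n$. Its annihilator in $\fgl$ is the centralizer of all $R_{ij}(u)$, which is $\fg$. So this subspace is $\fg^\perp$.

By Theorem \ref{thm:mo}(a), $\br$ is symmetric, so $\Tr(m'\,\br(m)) = \Tr(m\,\br(m'))$. Hence $\fg^\perp$ is the kernel of $\br : \fm \to \fg$. We conclude that
\begin{equation}
\label{eqn:linear}
\tau^{(n)}(m) \in X_{\leq n-1} \qquad \text{whenever } \br(m) = 0 .
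\end{equation}

Choose elements $m_\alpha \in \fm$ such that the $\br(m_\alpha)$ form a basis of $\fg$. By \eqref{eqn:commutator} and \eqref{eqn:linear}, $\gr X$ is spanned by ordered monomials in the $\tau^{(n)}(m_\alpha)$. By Theorem \ref{thm:mo}(d), these monomials map to a basis of $\gr Y$. Hence $\gr X \to \gr Y$ is an isomorphism, and so is $X \to Y$.
\end{proof}

\subsection{}
We close by describing the slice relations inside $Y$. For a word $\sx$, put
$$
T_{\sx}(u) = T_{i_1}(u+a_1)_1 \cdots T_{i_\ell}(u+a_\ell)_\ell .
$$
By Theorem \ref{thm:mo}(a), this matrix acts on $F_k[b]$ as $R_{k,\sx}(b-u)^{-1}$. Inverting \eqref{eqn:intertwiner} and using \eqref{eqn:factor}, we obtain
\begin{equation}
\label{eqn:slice relation}
C_i\, T_{\sm_i}(u) = z_i(u)\, T_{\sn_i}(u)\, C_i .
\end{equation}
Here $z_i(u)$ acts on $F_{k_1}[b_1] \otimes \dots \otimes F_{k_n}[b_n]$ by the scalar
$$
z_i(u) = \prod_{s \,:\, k_s = i} \frac{u-b_s+\hbar}{u-b_s}.
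$$
Thus $z_i(u)$ is central and records the characteristic classes of the framing space $W_i$.

\begin{corollary}
The coefficients of $z_i(u)$ lie in $Y$. The quotient of $Y$ by the relations $z_i(u) = 1$, for $i \in I$, is presented by \eqref{eqn:rtt} together with
$$
C_i\, T_{\sm_i}(u) = T_{\sn_i}(u)\, C_i, \qquad i \in I .
$$
\end{corollary}

\begin{proof}
Choose a vector $y$ with $C_iy = \vac$. Then \eqref{eqn:slice relation} gives
$$
\vac^*C_iT_{\sm_i}(u)\,y = z_i(u) \cdot \vac^*T_{\sn_i}(u)\,\vac .
$$
The last factor is an invertible series with coefficients in $Y$, so the coefficients of $z_i(u)$ lie in $Y$. The same formula shows that the additional relations force $z_i(u) = 1$. The converse follows from \eqref{eqn:slice relation}. Theorem \ref{thm:rtt} completes the proof.
\end{proof}

\end{document}
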